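# The minimalist conjecture for quadratic twists over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a global function field of odd characteristic, an irreducible pure Galois representation of any rank, and a point $s_0$. We prove that for 100% of quadratic twists, the $L$-function vanishes at $s_0$ only if its root number forces it to, and then to order one. In particular, Chowla's non-vanishing conjecture holds with density one over $\mathbb F_q(t)$, for every odd $q$ and at every point of the critical line. Also, 100% of the quadratic twists of any elliptic curve over such a field satisfy the Birch–Swinnerton-Dyer conjecture.

## 1. Introduction

Let $X$ be a smooth projective variety over $\mathbb F_q$, with $q$ a square. Ramachandran [R] showed that the order $\rho_X$ of $\zeta(X,s)$ at $s=\frac12$ is half the rank of $\mathrm{Hom}(E,\mathrm{Pic}\,X)$, where the supersingular curve $E$ acts as a square root of the Tate motive. This interprets central vanishing, but does not say how often it happens. The expected answer, going back to Chowla, Goldfeld and Katz–Sarnak, is: almost never, unless a functional equation forces it. We prove this for quadratic twists.

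Let $K=\mathbb F_q(C)$ be a global function field with $q$ odd, and let $G$ be its absolute Galois group. Fix an isomorphism $\overline{\mathbb Q}_2\cong\mathbb C$. There are $\asymp q^n$ quadratic characters of $G$ with conductor of degree at most $n$. A statement holds for *100%* of them if it fails for $o(q^n)$.

Let $\rho$ be a continuous $\overline{\mathbb Q}_2$-representation of $G$, and let $s_0\in\mathbb C$. If $q^{-s_0}$ is a 2-adic unit, there is a constant twist $W$ of $\rho$ with $L(W,s)=L(\rho,s+s_0)$. Call $(\rho,s_0)$ *symplectic* if $W$ is defined and has a nonzero alternating equivariant pairing $W\times W\to\overline{\mathbb Q}_2(1)$.

**Theorem A.** *Let $\rho$ be irreducible, pure, and unramified outside a finite set. Fix $s_0\in \mathbb C$.*

1. *If $(\rho,s_0)$ is not symplectic, then $L(\rho\otimes\chi,s_0)\ne0$ for 100% of quadratic characters $\chi$.*
2. *If $(\rho,s_0)$ is symplectic, then for 100% of $\chi$ the order of $L(\rho\otimes\chi,s)$ at $s_0$ is at most one. It is therefore $0$ or $1$ according as the root number is $+1$ or $-1$.*

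The field $K$ is fixed, and nothing is assumed about monodromy, ramification or the residual representation. By Lafforgue [La], every cuspidal automorphic $L$-function on $\mathrm{GL}_m$ over $K$ is a shift of such an $L(\rho,s)$.

**Corollary 1.** *For every odd $q$ and every $s_0$ on the critical line, the proportion of squarefree $f\in\mathbb F_q[t]$ of degree $n$ with $L(s_0,\chi_f)=0$ tends to $0$. Hence a fixed nonzero abelian variety is an isogeny factor of 0% of the Jacobians of the curves $y^2=f$, and $\rho_X=0$ for 100% of these curves.*

This is the case $\rho=1$. It is the folklore conjecture stated as Conjecture 1 in [KPS].

**Corollary 2.** *Let $A/K$ be an elliptic curve, or an abelian variety with $\mathrm{End}_KA=\mathbb Z$. Then 100% of its quadratic twists have analytic rank at most one. If $A$ is an elliptic curve, 100% of its twists satisfy the full Birch–Swinnerton-Dyer conjecture.*

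*Proof.* By Zarhin [Z], the Tate module over $\overline{\mathbb Q}_2$ is irreducible or a sum of two characters, so Theorem A applies. For elliptic curves the algebraic and analytic ranks agree in analytic rank $0$ by Tate's inequality, and in analytic rank $1$ by Qiu [Q]. Equality of ranks implies the leading term formula [KT]. ∎

**Previous results.** For $\rho=1$ and $K=\mathbb F_q(t)$, central vanishing can occur infinitely often (Li [Li]). Bui and Florea [BF] proved central non-vanishing for over 94% of characters. Ellenberg, Li and Shusterman [ELS] obtained the proportion $1-O(q^{-1/276})$ at any $s_0$.

The strongest earlier result is due to Koymans, Pagano and Shusterman [KPS]. They prove Corollary 1 when $q\equiv1\pmod 8$, $s_0=\frac12$ and $n$ is odd. They also obtain a rate of convergence, which we do not.

For abelian varieties, Ellenberg and Landesman [EL] proved a version of the minimalist conjecture under hypotheses on $A$ and in a limit $q\to\infty$; see also [LL]. Over $\mathbb Q$, Smith [S1, S2] proved the analogue for $2^\infty$-Selmer coranks of elliptic curves, and the analytic statement for elliptic curves is announced in [O].

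**Method and credit.** We follow Smith in working 2-adically, in products of sets of primes, with bilinear estimates in multiquadratic extensions. Varying the lattice is in the spirit of [S2]. The paper [KPS] uses repeated Cauchy–Schwarz (credited there to Koymans–Smith and to Smith), a bilinear cross term of a symmetric pairing, and the observation that a drop with positive probability at each level suffices. We use all three ideas.

The new ingredients are a single statement about symmetric pairings that controls *analytic* ranks (Theorem B), a local formula valid for every lattice (Proposition 5.3), and a resampling argument that cancels the terms of that formula which we cannot compute.

## 2. Colourings

### Notation

Let $\Sigma$ be a finite nonempty set of places, containing the ramified places of $\rho$, such that $U=C\setminus\Sigma$ has trivial Picard group. A *prime* is a closed point of $U$. For a finite set $D$ of primes put $G_D=\pi_1(U\setminus D)$. Write $\Pi\subset G$ and $\Pi_D\subset G_D$ for the geometric subgroups. The groups $\Pi_D$ have cohomological dimension at most $1$.

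Let $\chi_P$ be the quadratic Kummer character of a generator of the prime $P$, and put $\chi_D=\prod_{P\in D}\chi_P$. Every quadratic character is $\chi_0\chi_D$, with $\chi_0$ in a finite set. Absorbing $\chi_0$ into $\rho$, we need only treat $\chi_D$ for uniformly random $D$ of degree $n\to\infty$.

The inertia groups at primes die in $\Pi_\emptyset$, and they topologically generate the target of $(\chi_P):G\to\prod_P\{\pm1\}$. Also $\Pi_\emptyset$ is projective. So we can choose $\varphi\in G$ lifting the $q$-power Frobenius, and a homomorphic section $\iota:\Pi_\emptyset\to\Pi$, such that every $\chi_P$ is trivial on $\varphi$ and on the image of $\iota$.

Fix a generator of $\mathbb Z_2(1)$. A *marking* of a place $v$ of degree $d_v$ is a pair $(x_v,F_v)$ in a decomposition group. Here $x_v$ generates a Sylow pro-2 subgroup of inertia and maps to the fixed generator, and $F_v$ is an arithmetic Frobenius with $F_vx_vF_v^{-1}=x_v^{q^{d_v}}$. Put
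$$x_{v,j}=\varphi^jx_v\varphi^{-j},\qquad y_v=F_v\varphi^{-d_v}\in\Pi,\qquad\text{so that}\quad x_{v,d_v}=y_v^{-1}x_v^{q^{d_v}}y_v .$$
The index $j$ normally runs over $0\le j<d_v$. All places are marked. The marking of a random prime is conjugated by a Haar-random element of $G$.

### The main technical theorem

Let $A$ be a $\mathbb Z_2[G_\emptyset]$-module. By analogy with Fox colourings of links, a *colouring* of $A$ (for $D$) is a continuous affine action
$$g\cdot a=\chi_D(g)ga+b(g)$$
of $G_D$ on $A$, together with points $w_P\in A$ for $P\in D$, such that $w_P$ is fixed by $x_P$ and $F_P$. Thus $x_P$ acts by $a\mapsto2w_P-a$.

The *span* of a set of colours $w_P$ is the submodule generated by differences of points in the union of their orbits. The colouring is *full* if all its colours together span $A$. For finitely generated $A$, fullness can be tested modulo $2$. If we translate so that one colour is $0$, then all colours and all values of $b$ lie in the span.

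We use the following condition on a 2-adic representation.

**(L)** For each $v\in\Sigma$, the element $F_v$ has no eigenvalue $\pm1$ on $\ker(x_v^2-1)$, and no eigenvalue $\pm q^{d_v}$ on $\mathrm{coker}(x_v^2-1)$.

This condition passes to summands and extensions. It holds for pure representations of weight $-1$. Indeed, the kernel of the local monodromy operator then has weights $\le-1$, and its cokernel has weights $\ge-1$ [D, 1.8.4].

**Theorem B.** *Let $T$ be a $\mathbb Z_2$-lattice with a continuous action of $G_\emptyset$ and a nonzero symmetric equivariant pairing $B:T\times T\to\mathbb Z_2(1)$. Suppose $T\otimes\mathbb Q_2$ satisfies (L). Then*
$$\lim_{k\to\infty}\limsup_{n\to\infty}\ \Pr(T/2^k\text{ has a full colouring})=0 .$$

The simplest example is Ramachandran's square root $T=\mathbb Z_2(\frac12)$.

### Theorem B implies Theorem A

For $D\ne\emptyset$, the function $L(\rho\otimes\chi_D,s)$ is the reversed characteristic polynomial of Frobenius on
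$$H^1(\overline C,j_*(\rho\otimes\chi_D))\subset H^1(\Pi_D,\rho\otimes\chi_D),$$
evaluated at $q^{-s}$. The eigenvalues are 2-adic units, of weight one more than $\rho$ [D, 3.2.3]. So we may assume that $W$ is defined and has weight $-1$. Realise $W$ and its pairings over a finite extension $\Omega$ of $\mathbb Q_2$.

Suppose $D$ violates the conclusion. We construct a representation $V$ with a nonzero symmetric pairing to $\Omega(1)$, and a class in
$$H^1(G_D,V\otimes\chi_D)=H^1(\Pi_D,V\otimes\chi_D)^\varphi$$
that is nonzero in every irreducible quotient of $V$.

* If $W$ has a nonzero symmetric pairing, take $V=W$.
* If $W\not\cong W^\vee(1)$, take $V=W\oplus W^\vee(1)$. Poincaré duality supplies a nonzero class for the second summand.
* If $W$ is symplectic, the generalised $1$-eigenspace of Frobenius contains a stable plane $Y$. Take $V=W\otimes Y^\vee$ with its tautological class. The alternating forms on the two factors give a symmetric form. As $\mathrm{End}\,W$ is semisimple and $Y$ is unipotent, every equivariant map $V\to W$ is evaluation at an invariant vector of $Y$. That vector is the image of the class.

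There are at most two possibilities for $V$ up to isomorphism.

Represent the class by a cocycle $b$. The reflection $x_P$ has a unique fixed point $w_P\in V$, and $F_P$ fixes it too. The span $T$ of these points is a finitely generated $\mathbb Z_2$-module, and after translation we have a full colouring of $T$. By the property of the class, $\Omega T=V$. Composing the pairing with a suitable linear form $\Omega\to\mathbb Q_2$ gives a nonzero symmetric pairing on $T$.

The lattice $T$ depends on $D$, so we need compactness. Let $\mathcal O$ be the image of $\mathbb Z_2[G]$ in $\mathrm{End}\,V$. If $V$ is semisimple, so is $\mathcal O\otimes\mathbb Q_2$. Otherwise $\mathcal O\otimes\mathbb Q_2$ is a subalgebra of $\mathcal A[\epsilon]/(\epsilon^2)$ surjecting onto a simple algebra $\mathcal A$, so it is isomorphic to $\mathcal A$ or to $\mathcal A[\epsilon]/(\epsilon^2)$. In every case it has finitely many modules of each dimension, and they satisfy (L).

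Hence there are countably many isomorphism classes $T_1,T_2,\dots$ of $\mathcal O$-lattices of rank at most $\dim_{\mathbb Q_2}V$ with a nonzero symmetric pairing. Given $\varepsilon>0$, choose $k_i$ so that the limsup in Theorem B for $T_i/2^{k_i}$ is less than $2^{-i}\varepsilon$.

In each rank, the pairs consisting of an action of $\mathcal O$ and a symmetric equivariant pairing that is nonzero modulo $2$ form a compact space. The open conditions $T/2^{k_i}\cong T_i/2^{k_i}$ cover this space, so finitely many of them do. The exceptional $D$ therefore have upper density at most $\varepsilon$. ∎

## 3. Random primes

A prime is *large* if its degree exceeds $\exp\sqrt{\log n}$. A quantity is *negligible* if it tends to $0$ even after multiplication by $\exp((\log n)^a)$, for every fixed $a$.

Let $\Gamma$ be a finite quotient of $G_\emptyset$, and let $\sigma_P\in\Gamma$ be the image of $F_P$. With probability $1-o(1)$:

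* $|D|\le2\log n$, and at most $(\log n)^{2/3}$ primes of $D$ are not large;
* the large primes of $D$ have distinct degrees;
* every element of $\Gamma$ equals $\sigma_P$ for $\gg\log n$ large primes $P\in D$.

It suffices to check this for all effective divisors of degree $n$ on $U$, since a positive proportion are squarefree. A given divisor of degree $d$ divides a random one with probability $O(q^{-d})$. For $d\le n/2$ and $n$ large the probability is exactly $q^{-d}$. The assertions now follow from Chebotarev's theorem and the inequalities of Markov and Chebyshev.

Condition on the marked primes that are not large, and on the degrees and elements $\sigma_P$ of the large ones, subject to the properties above. We call the result a *box*. Its large marked primes are independent. We call them *free* and the others *fixed*. We also allow boundedly many large primes to be declared fixed. All estimates below are uniform in the box.

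Let $S$ be a set of boundedly many primes of degree at most $n$. Put $H=\Gamma\times\{\pm1\}^S$, a quotient of $G$. For $\sigma\in H$, a *random prime of type $\sigma$* is a random marked prime of a given large degree at most $n$, conditioned on $F_P\mapsto\sigma$. Let $G_\sigma\subset G$ be the preimage of $\langle\sigma\rangle$.

**Lemma 3.1.** *Let $\eta:G_\sigma\to\mathbb F_2$ be a homomorphism, unramified outside $\Sigma$ and a set of primes of total degree $O(n)$, and ramified above some prime outside $S$. For a random prime $P$ of type $\sigma$, the mean of $(-1)^{\eta(F_P)}$ is negligible.*

*Proof.* Detect $\sigma$ by characters of $\langle\sigma\rangle$. Their products with $(-1)^\eta$ are ramified characters of the fixed field of $G_\sigma$. The genus and the conductors are $O(n)$, so Weil's Riemann hypothesis gives the bound $O(nq^{-d_P/2})$. ∎

**Lemma 3.2.** *Let $A$ be a finite 2-primary $\Pi_D$-module with a filtration whose quotients are unramified at $D$. Then*
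$$Z^1(\Pi_D,A)\to Z^1(\Pi_\emptyset,\iota^*A)\oplus A^{\deg D},\qquad c\mapsto\big(c\circ\iota,\ (c(x_{P,j}))_{P,j}\big)$$
*is bijective. The same holds for inverse limits of such modules.*

*Proof.* Both sides are exact functors, since $H^2$ vanishes. So we may assume $A$ is unramified at $D$. The claim is then the Gysin sequence
$$0\to H^1(\Pi_\emptyset,A)\to H^1(\Pi_D,A)\to A^{\deg D}\to0.\qquad∎$$

Let $A$ be an $\mathbb F_2[H]$-module of bounded size, let $Q\notin S$ be a marked prime, and let $a\in A$. Define $\gamma_{Q,a}\in Z^1(\Pi_{S\cup Q},A)$ by $\gamma_{Q,a}(x_{Q,j})=\varphi^ja$, with all other coordinates zero. Its *defect* is the cocycle
$$g\mapsto\varphi^{-1}\gamma_{Q,a}(\varphi g\varphi^{-1})-\gamma_{Q,a}(g).$$

Suppose $F_Qa=a$. Then the defect vanishes on every $x_{Q,j}$, and on $x_{R,j}$ for $R\in S$ and $j<d_R-1$. So it has boundedly many possible values as $Q$ varies. If $Q$ and $Q'$ give the same defect, then $\gamma=\gamma_{Q,a}-\gamma_{Q',a}$ extends to a cocycle on $G$ with $\gamma(\varphi)=0$. In particular $\gamma(y_P)=\gamma(F_P)$.

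**Lemma 3.3.** *Let $P,Q$ be independent random primes of types $\sigma,\tau$. Let $a\in A^\tau$, and let $\lambda:A\to\mathbb F_2$ be a $\sigma$-invariant linear form that does not vanish on the orbit $Ha$. If $|f|,|f'|\le1$, then*
$$\mathbb E\ f(P)f'(Q)(-1)^{\lambda\gamma_{Q,a}(y_P)}$$
*is negligible.*

*Proof.* Split the $Q$ according to their defect and apply Cauchy–Schwarz in $P$. The terms with the same underlying prime $Q=Q'$ are negligible. In the other terms, $\lambda\gamma$ is a homomorphism on $G_\sigma$. It is ramified above $Q$ because $\gamma(gx_Qg^{-1})=ga$. Apply Lemma 3.1. ∎

## 4. Colourings modulo 4

In this section $T$ is any $G_\emptyset$-lattice, and $\bar T=T/2$. Choose $\Gamma$ so that the action on $T/4$, and all cocycles $G_\emptyset\to\bar T$, factor through $\Gamma$. Work in a box, and put $n_P=|\bar T^{\sigma_P}|=|\bar T_{\sigma_P}|$.

The *shadow* of a colouring of $T/4$ is the tuple $(b\circ\iota,\ b(\varphi),\ (\bar w_P)_P)$, where only the colours are reduced modulo $2$. Since $b(x_P)=2w_P$, the affine action on $\bar T$ factors through $\Gamma$. It is determined by the first two entries of the shadow.

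A *candidate* is any tuple of this shape whose first two entries define an affine action of $\Gamma$ on $\bar T$, with each $\bar w_P$ fixed by $\sigma_P$. There are $O(1)$ choices for the first two entries, and then at most $n_P$ choices for each $\bar w_P$. A candidate is *spanning* if its colours at the free primes span $\bar T$.

**Proposition 4.1.** *(a) With probability $1-o(1)$, every full colouring of $T/4$ has a spanning shadow.*

*(b) For large $n$, a given spanning candidate is a shadow with probability at most $C_0\prod_Pn_P^{-1}$. The constant $C_0$ depends only on $T$ and $U$.*

*Proof.* (a) Suppose the free colours of a full colouring span $T_1/2T$ modulo $2$, with $T_1\ne T$. Translate so that one free colour is $0$. Then $b$ and the free colours take values in $T_1$, but some fixed colour does not.

So $b$ gives a cocycle with values in $T_1/2T_1$ that is unramified at the free primes and ramified at some fixed prime. There are $\exp O((\log n)^{2/3})$ such cocycles.

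For a free $P$ with $\sigma_P=1$ we have $b(F_P)=(1\mp1)w_P\in2T_1$. By Lemma 3.1, each cocycle in our list kills all these $F_P$ with probability at most $(2/3)^{c\log n}$, for some $c>0$. A union bound proves (a).

(b) Let $\mathcal N$ be the group of maps $a\mapsto\pm a+2v$ of $T/4$. It is an $\mathbb F_2$-vector space. Affine automorphisms act on it by conjugation, through their reductions modulo $2$. So the candidate makes $\mathcal N$ a $\Gamma$-module.

Let $a_P\in\mathcal N^{\sigma_P}$ be the reflection in a lift $w_P$ of $\bar w_P$. Define
$$\pi_P:\mathcal N\to\bar T_{\sigma_P},\qquad \nu\mapsto(\nu(w_P)-w_P)/2 .$$
Neither depends on the lift. The map $\pi_P$ is $\sigma_P$-invariant, and $\pi_P(ga_Q)=g\cdot\bar w_Q-\bar w_P$. Write $\gamma_Q=\gamma_{Q,a_Q}$.

Suppose the candidate is a shadow. By Lemma 3.2, each $g\in\Pi_D$ acts on $T/4$ as $\iota(g)$ followed by $\sum_Q\gamma_Q(g)\in\mathcal N$. The condition $y_P\varphi^{d_P}\cdot w_P=w_P$ therefore gives
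$$\sum_{Q\in D}\pi_P\gamma_Q(y_P)=e_P\quad\text{in }\bar T_{\sigma_P},\tag{$E_P$}$$
where $e_P$ depends only on the candidate and the marked prime $P$.

Choose at most $\dim\bar T+1$ free primes whose colours span $\bar T$, and call them *pivots*. Then for every $P$ and every nonzero linear form $\lambda_P$ on $\bar T_{\sigma_P}$,
$$\lambda_P\pi_P\text{ does not vanish on }\Gamma a_Q\text{, for some pivot }Q.\tag{$*$}$$

Expand the equations $(E_P)$ for the non-pivots $P$ in characters $(\lambda_P)$. Suppose $\lambda_P\ne0$ for some free $P$, and take $Q$ as in $(*)$. The only term involving both $P$ and $Q$ is $\lambda_P\pi_P\gamma_Q(y_P)$, so the contribution is negligible by Lemma 3.3.

Let $S_0$ be the set of fixed primes. It remains to show that the equations for $P\in S_0$ hold with probability $O(\prod_{S_0}n_P^{-1})$.

Let $\mathcal S$ be the group of tuples $\lambda=(\lambda_P)_{P\in S_0}$ for which some $\eta\in H^1(G_{S_0},\mathcal N^\vee)$ is locally trivial at $\Sigma$ and satisfies $\eta(x_P)=\lambda_P\pi_P$ for all $P\in S_0$. The obstructions lie in $H^2(G_\emptyset,\mathcal N^\vee)$ and in the local $H^1$ at $\Sigma$. So $\mathcal S$ has bounded index among all tuples. Choose $\eta$ linearly in $\lambda$.

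Let $Q,Q'$ be two values of a pivot that give the same defect. The local invariants of $\eta\cup(\gamma_Q-\gamma_{Q'})$ sum to zero. This says that
$$\sum_{P\in S_0}\lambda_P\pi_P\gamma_Q(y_P)-\langle\eta(F_Q),a_Q\rangle$$
depends on $Q$ only through its defect.

Now fix all non-pivots. For each of the boundedly many choices of defects, our equations prescribe
$$\sum_{Q\text{ pivot}}\langle\eta(F_Q),a_Q\rangle\qquad\text{for every }\lambda\in\mathcal S.$$
If $\lambda\ne0$, this sum has negligible bias, by $(*)$ and Lemma 3.1. So the probability is $O(1/|\mathcal S|)$. All negligible errors can be absorbed, because $\prod n_P\le n^{O(1)}$. ∎

In particular, the expected number of spanning shadows is $O(1)$. Colourings that are not full can be much more numerous, so we also need the following.

**Lemma 4.2.** *For every $T$ and $j$ there is a $k$ such that the number of colourings of $T/2^j$ that lift to $T/2^k$ is bounded in probability as $n\to\infty$.*

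*Proof.* Let $\mathcal C(A)$ be the group of colourings of $A$ that vanish at one chosen prime of $D$. It suffices to treat these. The functor $\mathcal C$ is left exact.

First suppose $T\otimes\mathbb Q_2$ is irreducible. There is an $e$ such that every stable sublattice $T'\not\subset2T$ of $T$ contains $2^eT$. Put $k=e+2$. An element of $\mathcal C(T/2^k)$ either lies in $\mathcal C(2T/2^kT)$, or is a full colouring of $T'/2^kT$ for one of these finitely many $T'$.

In the second case it gives a full colouring of $T'/4T'$. Its reduction modulo $2T'$ is determined by its shadow, and in turn determines its reduction modulo $2T$. By Proposition 4.1, the size $a$ of the image of $\mathcal C(T/2^k)$ in $\mathcal C(T/2)$ is bounded in probability. Filtering by powers of $2$ shows that the image of $\mathcal C(T/2^{k+j})$ in $\mathcal C(T/2^j)$ has size at most $a^j$.

In general, use induction along an exact sequence of lattices $0\to T'\to T\to T''\to0$. Choose $k'$ for $(T',j)$, and then $k$ for $(T'',k')$. The kernel of $\mathcal C(T/2^k)\to\mathcal C(T''/2^{k'})$ has index bounded in probability. It reduces into $\mathcal C(T'/2^{k'})$, whose image modulo $2^j$ has size bounded in probability. ∎

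## 5. A local formula

Let $T$ and $B$ be as in Theorem B, with $B$ scaled to be nonzero modulo $2$. Choose $\delta,\delta'\in\bar T$ with $B(\delta,\delta')=1$.

### Duality

Let $A,A'$ be $G_\emptyset$-modules with an equivariant pairing $\langle\,,\rangle$ to a module $M$ on which $G$ acts by the cyclotomic character. Twist $A$ and $A'$ by $\chi_D$. A star denotes the transpose of a bilinear expression, obtained by exchanging the roles of $A$ and $A'$.

For $c\in Z^1(\Pi_D,A)$ and $t\in A$, put
$$c^+(g)=\varphi^{-1}\big(c(\varphi g\varphi^{-1})+(\varphi g\varphi^{-1}-1)t\big).$$
Then $c$ extends to $G_D$ with $c(\varphi)=t$ if and only if $c^+=c$. Put
$$\ell c=(c(x_{v,j}))_{v\in\Sigma,\,j},\qquad r=\big(\ell c,\ (c(y_v))_{v\in\Sigma},\ t\big).$$
Both $\ell c$ and $\ell c^+$ are linear functions of $r$. Use the same notation, with primes, for $A'$, and set
$$\langle\ell c,\ell c'\rangle=\sum_{v\in\Sigma,\,j} q^{-j}\langle c(x_{v,j}),c'(x_{v,j})\rangle .$$

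Since $H^2(\Pi_D,M)=0$, there is a function $z:\Pi_D\to M$ with $z(gg')=z(g)+z(g')+\langle c(g),gc'(g')\rangle$. Define
$$\Theta(c,c')=\sum_{P\in D,\,j}q^{-j}z(x_{P,j}^2)+2\sum_{v\in\Sigma,\,j}q^{-j}z(x_{v,j}).$$
The residues of a homomorphism $\Pi_D\to M$ sum to zero, so $\Theta$ does not depend on $z$. As $x_P$ acts by $-1$,
$$\Theta(c,c')=2\sum_{v\in D\cup\Sigma,\,j}q^{-j}z(x_{v,j})-\sum_{P\in D,\,j}q^{-j}\langle c(x_{P,j}),c'(x_{P,j})\rangle.\tag{1}$$

**Lemma 5.1.** *There is an integral bilinear expression $\beta(r,r')$, depending on $D$ only through the signs $\chi_D(x_v)$ and $\chi_D(y_v)$ for $v\in\Sigma$, such that*
$$\Theta(c^+,c'^+)-\Theta(c,c')=2\beta(r,r'),\tag{2}$$
$$(\Theta+\Theta^*)(c,c')=2\langle\ell c,\ell c'\rangle,\qquad(\beta+\beta^*)(r,r')=\langle\ell c^+,\ell c'^+\rangle-\langle\ell c,\ell c'\rangle.\tag{3}$$
*The last identity holds for arbitrary tuples $r,r'$.*

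*Moreover, for $A=A'=T$ there is a constant $k_0$ with the following property. If $\ell c^+\equiv\ell c$ and $\ell c'^+\equiv\ell c'$ modulo $2^k$, then $\beta(r,r')\equiv0$ modulo $2^{k-k_0}$.*

*Proof.* Give $\mathcal H=A\times A'\times M$ the group law
$$(a,a',m)(e,e',m')=(a+e,\ a'+e',\ m+m'+\langle a,e'\rangle).$$
The triple $(c,c',z)$ defines a homomorphism $\psi:\Pi_D\to\mathcal H\rtimes G_D$. Put $f=(t,t',0)\varphi$. The homomorphism $g\mapsto f^{-1}\psi(\varphi g\varphi^{-1})f$ corresponds to a triple $(c^+,c'^+,z^+)$.

For $P\in D$, the element $x_P^2$ acts trivially, and $c,c'$ vanish on it. Hence
$$z^+(x_{P,j}^2)=q^{-1}z(x_{P,j+1}^2),\qquad z(x_{P,d_P}^2)=q^{d_P}z(x_P^2).$$
So $P$ contributes nothing to the left side of (2).

For $v\in\Sigma$, the same two relations hold for the elements $x_{v,j}$, up to bilinear expressions in $r,r'$. The values of $z$ therefore cancel in
$$\beta=\sum_{v\in\Sigma,\,j}q^{-j}(z^+-z)(x_{v,j}).$$
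This proves (2). The computation takes place in the free group on the $x_{v,j}$ and $y_v$, so it defines $\beta$ for arbitrary $r,r'$.

If $z$ serves for $(c,c')$, then $\langle c,c'\rangle-z$ serves for $(c',c)$, compatibly with the operation $+$. This gives (3).

For the last claim, note that $\ell c^+=\ell c$ is one of finitely many linear systems in $r$ over $\mathbb Z_2$. So for some $k_0$, any solution modulo $2^k$ is congruent modulo $2^{k-k_0}$ to an exact solution. An exact solution defines, for each $v$, a cocycle on the abstract group
$$\langle\varphi\rangle*\langle x_v,F_v\mid F_vx_vF_v^{-1}=x_v^{q^{d_v}}\rangle .$$
For the second factor, with rational coefficients, $H^0$ and $H^2$ vanish by (L). Its Euler characteristic is zero, so $H^1$ vanishes too. A pair of exact solutions therefore lifts to a homomorphism into the rational version of $\mathcal H\rtimes G_D$, with $\varphi\mapsto f$. For this lift $z^+=z$, so $\beta=0$. ∎

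### Coordinates

Put $k_1=k_0+3$. Fix $h\ge10$, and put $\kappa=h+k_1+10$.

The twist of $T\otimes\mathbb Z_2[\sqrt q]$ by $\sqrt q^{\,-\deg}$ is an orthogonal representation. Choose a finite quotient $\Gamma_1$ of $G_\emptyset$ through which it factors modulo $2^\kappa$. The group $G_\emptyset$ has finite 2-cohomological dimension, and so has no element of order $2$. By compactness we may enlarge $\Gamma_1$ so that *all its involutions act trivially* on this module.

Let $\Lambda=\mathbb Z_2[\sqrt q][\Gamma_1]$, with the anti-involution $*$ that inverts group elements. Map $G$ to $\Lambda^\times$ by $g\mapsto\sqrt q^{\,\deg g}g$. The constructions above are natural. Taking $A=A'=\Lambda$ and $\langle a,a'\rangle=a^*a'$ expresses them by matrices over $\Lambda$. These matrices then apply to $(T,B)$ modulo $2^\kappa$.

On $\Lambda$-modules the functor $Z^1(\Pi_\emptyset,-)$ is exact, so it is represented by a finitely generated projective module. Hence there are $g_1,\dots,g_m\in\Pi_\emptyset$ for which evaluation $Z^1(\Pi_\emptyset,A)\to A^m$ has a natural retraction.

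Consider vectors $u$ with one coordinate $u_P$ for each $P\in D$, and one further block $u_0=(b_1,\dots,b_m,b_\varphi)$. Put $t=b_\varphi/2$. Define the cocycle $c_u$ by letting $2c_u\circ\iota$ be the retraction of $(b_i)$, and
$$c_u(x_{P,j})=\varphi^ju_P+(1+\varphi+\dots+\varphi^{j-1})b_\varphi .\tag{4}$$
Then $c_u^+$ satisfies (4) for $j<d_P-1$, while
$$c_u^+(x_{P,d_P-1})=\varphi^{-1}\big(\chi_D(y_P)\,y_P^{-1}(u_P-2c_u(y_P))-b_\varphi\big).\tag{5}$$
In (5), $y_P^{-1}$ acts without the twist.

Let $\mathcal W$ parametrise the cocycles $c$ that satisfy (4) for $j<d_P-1$. Its coordinates are $(u_P,\,c(x_{P,d_P-1}))$ in block $P$, and $((2c(\iota g_i))_i,\,b_\varphi)$ in block $0$. Write $\Phi_0u=c_u$ and $\Phi u=c_u^+$ for the two resulting maps to $\mathcal W$.

By Lemma 3.2, a colouring of $T/2^k$ is determined by its vector $u=((w_P);\,b(\iota g_i),\,b(\varphi))$, with $b=2c_u$ on $\Pi_D$. The vectors that arise are exactly those for which $(b_i)$ comes from a cocycle and
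$$\Phi u\equiv\Phi_0u\pmod{2^k}.$$

We regard $\Theta$ as a form on $\mathcal W$, and $\ell$ and $r$ as linear maps whose targets consist of a block $0$ alone. As above, *coordinates in block $0$ are always twice the values of cocycles*. All our matrices now have blocks of bounded size, indexed by $D\cup\{0\}$. Let $\Delta$ be the diagonal matrix equal to $1$ on the blocks of primes and to $2$ on block $0$.

A family of matrices $X(D)$ is *regular* if
$$X(D)=\sum_{J\subset D}2^{|J|-1}X_J,$$
where each $X_J$ has the following properties:

* it has entries in $\Lambda$ and depends only on the marked primes in $J$;
* it is supported on $(J\cup\{0\})^2$;
* if $|J|\ge2$, its diagonal blocks at primes are even.

A form is regular if its matrix is. A linear map is regular if its matrix is $\Delta X$ with $X$ regular.

**Lemma 5.2.** *The form $\Theta$ and the maps $\ell,r,\Phi_0$ are regular. Also $\Phi=\Phi_1+\epsilon\Phi_2$, where $\Phi_1,\Phi_2$ are regular and $\epsilon$ is diagonal with entry $\chi_D(y_P)$ at $P$.*

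*Proof.* Apply Lemma 3.2 to the module $\Lambda[\{\pm1\}^D]$, and specialise at the characters $\chi_{D'}$ for $D'\subset D$. A specialised cocycle whose coordinates vanish on $D\setminus D'$ is inflated from $\Pi_{D'}$.

Consider a value $c(g)$, or the first sum in (1), and take the coefficient of given coordinates from Lemma 3.2. Let $J_0$ consist of the primes carrying these coordinates, together with $P$ when $g=y_P$. For $J_0\subset D'\subset D$, the coefficient is a fixed $\Lambda$-linear combination of the functions
$$D'\mapsto\prod_{R\in D'}e_R=\sum_{J\subset D'}\prod_{R\in J}(e_R-1),\qquad e\in\{\pm1\}^D.\tag{6}$$
So the coefficient expands as a sum over $J\supset J_0$, in which the term for $J$ is divisible by $2^{|J\setminus J_0|}$. By Möbius inversion, that term depends only on $J$.

In (1), in (5), and in block $0$, these expressions are multiplied by $2$. A block $(P,Q)$ with $P\ne Q$ thus receives the factor $2\cdot2^{|J|-2}$, and a block $(P,P)$ receives $2\cdot2^{|J|-1}$. A coordinate $b_i$ costs a factor $\frac12$ but adds no prime to $J_0$. The coordinate $b_\varphi$ enters through (4), one prime at a time. The remaining terms involve at most one prime. These are the required divisibilities. ∎

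The *record* of $J$ consists of the matrices $X_J$ modulo $2^\kappa$ for these families, together with the signs $\chi_Q(x_v)$ and $\chi_Q(y_v)$ for $Q\in J$ and $v\in J\cup\Sigma$. For $|J|\le\kappa$ it has boundedly many possible values.

Let $\mathcal K_k(D)$ be the set of reductions modulo $4$ of full colourings of $T/2^k$. We identify its elements with their vectors $u$. For $2\le k\le\kappa$, this set is determined by the records of the subsets of $D$ of size at most $k$.

### The formula

Let $I=S\cup\{P,Q\}$ be a tuple of $h+1$ marked primes, all with $\sigma=1$ in $\Gamma$. Using the module $\bar T[\{\pm1\}^S]$, define
$$\theta(I)=B\big(\delta,\ \text{coefficient of }(-1,\dots,-1)\text{ in }\gamma_{Q,\delta'}(y_P)\big)\in\mathbb F_2 .$$

**Proposition 5.3.** *Let $I,\tilde I$ be two such tuples with the same degrees. For $\nu=1,\dots,4$, let $D_\nu\supset I$ be a set of marked primes whose elements $\sigma_R$ generate $\Gamma$. Let $\tilde D_\nu$ be obtained from it by replacing $I$ with $\tilde I$. Assume:*

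1. *corresponding subsets of $D_\nu$ and $\tilde D_\nu$ have equal records, whenever they have size at most $\kappa$ and do not contain the whole tuple;*
2. *there are vectors $u^\nu\in\mathcal K_{h+k_1}(D_\nu)\cap\mathcal K_{h+k_1}(\tilde D_\nu)$ that agree modulo $2$ on $S\cup\{0\}$, and whose coordinates at $(P,Q)$ modulo $2$ are $(0,0)$, $(\delta,0)$, $(0,\delta')$ and $(\delta,\delta')$.*

*Then $\theta(I)=\theta(\tilde I)$.*

*Proof.* We omit $\nu$ from the notation. Write $\tilde X=X(\tilde D)$ and $\partial X=(X-\tilde X)/2^h$. The Leibniz rule holds below up to multiples of $2^h$. The matrices $\Phi_0$, $\epsilon$ and $\beta$ are the same for $D$ and $\tilde D$. Call a quantity *universal* if it does not depend on $\nu$.

**Step 1: local matrices.** Call a matrix $Z$ over $\Lambda$, given for each $\nu$, *local* if:

* modulo $2$, it is universal and supported on $(I\cup\{0\})^2$;
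* its diagonal blocks $Z_{RR}$ at primes are even, and modulo $4$ they are universal for $R\in I$ and zero for $R\notin I$.

If $X$ is regular, assumption 1 gives
$$\partial X\equiv X_I-X_{\tilde I}+2\sum_{R\in D\setminus I}(X_{I\cup R}-X_{\tilde I\cup R})\pmod4 .$$
So $\partial X$ is local.

For regular $X$, the blocks $X_{RR'}$ at distinct primes are even, and on $I$ they are universal modulo $4$. For $R\in I$, the blocks $X_{RR}$, $X_{R0}$, $X_{0R}$ and $2X_{00}$ are universal modulo $2$. The formula
$$(X\Delta Z)_{ij}=\sum_RX_{iR}Z_{Rj}+2X_{i0}Z_{0j}$$
now shows that $X\Delta Z$ is local when $Z$ is. The same holds for $Z\Delta X$. Multiplication by $\epsilon$, or by $\beta$ in block $0$, also preserves locality, since both are universal modulo $2$.

**Step 2: a Hermitian form.** The form $Y=\partial\Theta-2\langle\ell\,\cdot\,,(\partial\ell)\,\cdot\,\rangle$ on $\mathcal W$ is local. By (3) it is skew modulo $2^h$. The operation $*$ permutes the coefficients of a matrix over $\Lambda$. Keep one coefficient of $Y$ from each orbit of size two, by a universal rule. This gives a local form $Y_1$ with $Y_1-Y_1^*\equiv Y\pmod4$. Define
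$$Z(u,u')=\Theta(\partial\Phi\,u,\Phi u')-2\beta(\partial r\,u,ru')+Y_1(\Phi u,\Phi u')-Y_1(\Phi_0u,\Phi_0u').$$
By Step 1, $Z$ is local.

Write $c=\Phi_0u$, $c^+=\Phi u$ and $r=ru$, and similarly for $u'$. By (3),
$$\Theta^*(c^+,\partial c'^+)=-\Theta(c^+,\partial c'^+)+2\langle\ell c^+,\ell\,\partial c'^+\rangle,$$
$$\beta^*(r,\partial r')=-\beta(r,\partial r')+\langle\ell c^+,\partial(\ell c'^+)\rangle-\langle\ell c,(\partial\ell)c'\rangle .$$
Substitute these into $Z-Z^*$. The terms involving $\ell$ cancel against those in $Y$. Modulo $4$ we are left with
$$\Theta(\partial c^+,c'^+)+\Theta(c^+,\partial c'^+)+(\partial\Theta)(c^+,c'^+)-(\partial\Theta)(c,c')-2\beta(\partial r,r')-2\beta(r,\partial r').$$
This vanishes, by applying $\partial$ to (2). So $Z\equiv Z^*\pmod4$ as matrices over $\Lambda$.

**Step 3: $Z(u^\nu,u^\nu)\equiv0\pmod4$.** Put $k=h+k_1$. Lift $u^\nu$ to vectors $u$ and $u'$ of colourings modulo $2^k$, for $D$ and $\tilde D$ respectively. Modulo $2^k$ we have
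$$\tilde\Phi u'\equiv\Phi_0u',\qquad\tilde\Phi u\equiv\Phi_0u-2^h\partial\Phi\,u,\qquad\tilde ru=ru-2^h\partial r\,u .$$
Lemma 5.1, applied to the doubled values, gives $2\beta(ru,\tilde ru')\equiv0\pmod{2^{h+2}}$. So identity (2) for $\tilde D$, evaluated at $(u,u')$, gives
$$\tilde\Theta(\partial\Phi\,u,\tilde\Phi u')-2\beta(\partial r\,u,\tilde ru')\equiv0\pmod4 .$$
This form is integral, and removing the tildes does not change it modulo $4$. We may therefore also replace $u'$ by $u$. The two terms involving $Y_1$ cancel because $\Phi u\equiv\Phi_0u$.

**Step 4: comparing the four values.** Since $B$ is symmetric, Step 2 gives
$$Z(u,u)\equiv\sum_{R\in D}Z_{RR}(u_R,u_R)+2\sum_{i<j}Z_{ij}(u_i,u_j)+Z_{00}(u_0,u_0)\pmod4,$$
for any ordering of $D\cup\{0\}$. By locality, the first two sums are universal functions of the coordinates of $u$ modulo $2$ on $I\cup\{0\}$.

We claim that the last term has the same value for all four $\nu$. As $Z_{00}$ is Hermitian modulo $4$, its value depends only on $u_0$ modulo $2$. Two of the matrices $Z_{00}$ differ by $2Z'$, with $Z'$ Hermitian modulo $2$. Modulo $2$, each diagonal entry of $Z'$ is $a+a^*$ plus a combination of elements of order at most $2$. Those elements act trivially. So $Z'(u_0,u_0)$ is, modulo $2$, a combination of values $B(b(g),b(g))$.

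Now $a\mapsto B(a,a)$ is an invariant linear form on $\bar T$. Hence $g\mapsto B(b(g),b(g))$ is a homomorphism $\Gamma\to\mathbb F_2$. It kills every $\sigma_R$, because $b(F_R)\equiv(1-\sigma_R)w_R\pmod 2$. So it is zero, which proves the claim.

Sum the four congruences of Step 3 with signs $+,-,-,+$. Only the cross term between $P$ and $Q$ survives, so
$$Z_{QP}(\delta',\delta)\equiv0\pmod2 .$$

Finally, take $u$ and $u'$ supported at $Q$ and $P$, lifting $\delta'$ and $\delta$. Since $\sigma_P=\sigma_Q=1$, the maps $\Phi$ and $\Phi_0$ agree on them modulo $2$. The terms involving $Y_1$ therefore cancel modulo $2$, and the term involving $\beta$ is even. By (1) and (5),
$$Z_{QP}(\delta',\delta)\equiv B\big(\partial(2c_u(y_P)),\delta\big)\pmod2 .$$
In (6), the product $\prod_{R\in S}(e_R-1)$ equals $(-2)^{h-1}$ if every $e_R=-1$, and equals $0$ otherwise. So the right side is $\theta(I)-\theta(\tilde I)$. ∎

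## 6. Proof of Theorem B

Say that a prime $P$ *splits* for $S$ if $\chi_R(F_P)=1$ for all $R\in S$.

**Lemma 6.1.** *Let $I=S\cup\{P,Q\}$ consist of free primes of a box, all with $\sigma=1$. For each $i\in I$, let $f_i$ be a function of the tuple that is bounded by $1$ and does not depend on the $i$-th prime. Then*
$$\mathbb E\Big[\mathbf 1_{P,Q\text{ split}}\ (-1)^{\theta(I)}\prod_{i\in I}f_i\Big]$$
*is negligible.*

*Proof.* Apply Cauchy–Schwarz once for each $R\in S$. This removes $f_R$ and introduces an independent copy $R'$ of $R$. We may discard the terms in which some $R$ and $R'$ have the same underlying prime.

Fix all the $R$ and $R'$. What remains is a bilinear average over $P,Q$ that split for $S\cup S'$. Its phase is $\lambda\gamma_{Q,\delta'}(y_P)$ for the module $\bar T[\{\pm1\}^{S\cup S'}]$, where
$$\lambda(a\otimes e)=B(\delta,a)\prod_{R\in S}\big(\mathbf 1_{e_R=-1}+\mathbf 1_{e_{R'}=-1}\big).$$
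Taking every $e_R=-1$ and every $e_{R'}=1$ shows that $\lambda$ does not vanish on the orbit of $\delta'$. Apply Lemma 3.3. ∎

**Proposition 6.2.** *For each fixed $h\ge10$,*
$$\Pr(\mathcal K_{h+k_1}\ne\mathcal K_h)\ \ge\ \tfrac1{10}\Pr(\mathcal K_h\ne\emptyset)-o(1).$$

*Proof.* It suffices to work in a box. Let $M$ and $N$ be large constants. Choose a *pool* of $h-1+N$ free positions with $\sigma=1$, and let $S$ be the first $h-1$ of them. Draw the pool primes once, and draw all other free primes $M$ times independently. This gives samples $D_1,\dots,D_M$, each with the distribution of the box.

Let $\mathcal F$ be the $\sigma$-algebra generated by all marked primes outside the pool, and by the records of all subsets of size at most $h$ of each sample. It determines every $\mathcal K_h(D_i)$, and which pool primes split for $S$.

Call sample $i$ *stable* if $\mathcal K_{h+k_1}(D_i)=\mathcal K_h(D_i)$. Call it *bad* if $\mathcal K_h(D_i)\ne\emptyset$ and
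$$\Pr(i\text{ is stable}\mid\mathcal F)>0.9 .$$
It suffices to show that $\limsup_n\Pr(\text{sample }1\text{ is bad})$ can be made arbitrarily small by the choice of $M$ and $N$.

A *rectangle* consists of four distinct samples, an element of $\mathcal K_h$ for each, and two split pool primes $P,Q\notin S$, such that the four vectors have the pattern modulo $2$ described in Proposition 5.3. Let $\mathcal E\in\mathcal F$ be the event that some four bad samples carry a rectangle.

*Bad samples rarely carry a rectangle.* On $\mathcal E$, choose such a rectangle $\mathcal F$-measurably. Let $\mathcal E'\subset\mathcal E$ be the event that its four samples are all stable. Then $\Pr(\mathcal E')\ge0.6\Pr(\mathcal E)$.

Fix one of the boundedly many sets of positions $I=S\cup\{P,Q\}$, and condition on all marked primes outside $I$. Partition the possible tuples at $I$ according to the records, in all samples, of the subsets of size at most $\kappa$ that do not contain $I$. There are $\exp((\log n)^{O(1)})$ cells. The indicator of each cell is a product $\prod f_i$ as in Lemma 6.1.

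The data generating $\mathcal F$ are constant on each cell, because $|I|=h+1$. Consider a cell on which the chosen rectangle uses $I$. By Proposition 5.3, $\theta$ is constant on the part of this cell lying in $\mathcal E'$. By Lemma 6.1, that part has at most half the measure of the cell, up to a negligible additive error.

Summing over cells and over $I$ gives $\Pr(\mathcal E')\le0.5\Pr(\mathcal E)+o(1)$. Hence $\Pr(\mathcal E)=o(1)$.

*Many samples always carry a rectangle, outside a small event.* Let $N'$ be the number of split pool primes outside $S$. By Lemma 3.1 it is asymptotically binomial with parameters $N$ and $2^{1-h}$.

Condition on the pool, and regard its primes as fixed. The samples are then independent. By Proposition 4.1(b), the expected number of spanning shadows of one sample with prescribed colours at the $N'$ split primes is $O(|\bar T|^{-N'})$. The implied constant does not depend on $M$ or $N$.

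Take four samples and a spanning shadow of each. At each split prime their colours form a column in $\bar T^4$. The expected number of such choices for which $(0,\delta,0,\delta)$ or $(0,0,\delta',\delta')$ fails to occur as a column is
$$O\big(M^4(1-|\bar T|^{-4})^{N'}\big).$$
Given $M$ and $\varepsilon>0$, choose $N$ so that the mean of this bound is less than $\varepsilon$ for large $n$.

Combine this with Proposition 4.1(a). Outside an event of probability $\varepsilon+o(1)$, any four vectors from the sets $\mathcal K_h$ of distinct samples that agree modulo $2$ on $S\cup\{0\}$ belong to a rectangle. There are $|\bar T|^{m+h}$ possible patterns on $S\cup\{0\}$. So outside this event and $\mathcal E$, at most $3|\bar T|^{m+h}$ samples are bad. By symmetry,
$$\Pr(\text{sample }1\text{ is bad})\le3|\bar T|^{m+h}/M+\varepsilon+o(1).$$
This can be made arbitrarily small. ∎

**End of the proof.** By Lemma 4.2 there is an $h_0\ge10$ such that $|\mathcal K_{h_0}|$ is bounded in probability. Given $\varepsilon>0$, choose $N_0$ with $\limsup_n\Pr(|\mathcal K_{h_0}|>N_0)\le\varepsilon$.

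The sets $\mathcal K_k$ decrease as $k$ grows, so for $k\ge h_0$ they shrink at most $|\mathcal K_{h_0}|$ times. Sum Proposition 6.2 over $h=h_0+ik_1$ for $0\le i<a$. This gives
$$\frac a{10}\,\limsup_n\Pr(\mathcal K_{h_0+ak_1}\ne\emptyset)\le N_0+a\varepsilon .$$
Divide by $a$, let $a\to\infty$, and then let $\varepsilon\to0$. This proves Theorem B, and with it Theorem A. ∎
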